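\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\cH}{\mathcal{H}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand*{\SV}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\newcommand*{\ori}{\mathrm{or}}

\title{Every positive rational number is the simplicial volume of a complex projective surface}
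\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the values taken by the simplicial volume on smooth complex projective varieties.
We show that they are dense in $[0,\infty)$ in every complex dimension at least two; in particular, there is no gap at zero for K\"ahler manifolds.
For surfaces we compute the simplicial volume of our examples exactly, and find that every positive rational number occurs.
The examples have ample canonical bundle, and their fundamental groups are virtually products of surface groups.
A related argument solves a problem of Gaifullin: in real dimension at least four, the manifolds that virtually dominate all others can have arbitrarily small simplicial volume.
\end{abstract}

\section{Introduction}
This paper answers the following question about Gromov's simplicial volume $\SV{X}$.

\begin{question}\label{q:gap}
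Fix $n\ge2$.
Is there an $\varepsilon>0$ such that every smooth complex projective variety $X$ of dimension $n$ satisfies either $\SV X=0$ or $\SV X\ge\varepsilon$?
\end{question}

Among all closed oriented manifolds, such a gap exists in real dimensions $2$ and $3$.
Heuer and L\"oh \cite{HL21} proved that it disappears in every dimension $d\ge4$, where the simplicial volumes are dense in $[0,\infty)$, and that every nonnegative rational number is the simplicial volume of a $4$-manifold.
Their manifolds come from surgery, starting from groups with prescribed stable commutator lengths; for the rational values they use a central extension of Thompson's group $T$.
This method provides no complex structure, and to our knowledge the gap problem has remained open for projective and for K\"ahler manifolds.

There are reasons to expect a gap in this more rigid setting.
The algebraic counterpart of the simplicial volume, the volume of the canonical bundle, has one in each dimension \cite{HM06,Tak06,Tsu06}.
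Moreover, the usual way of proving that $\SV X>0$ is to map $X$ with nonzero degree to a product of curves or to another locally symmetric manifold, and this gives a lower bound depending only on $n$.
Nevertheless, the answer to Question~\ref{q:gap} is negative.

Our examples are built around the following homology classes.
Throughout the paper, $C$ is a smooth projective curve of genus $2$.

\begin{definition}\label{def:e}
For $I\subseteq\{1,\dots,D\}$, let $C^I\subseteq C^D$ be the subvariety obtained by fixing the coordinates outside $I$.
We set
\[ e_{n,D}=\sum_{\abs I=n}[C^I]\ \in\ H_{2n}(C^D;\R). \]
\end{definition}

Although $e_{n,D}$ has $\binom Dn$ summands, its $\ell^1$-seminorm stays bounded as $D$ grows.
On the other hand, a general $n$-plane in $\Sym^D\PP^1=\PP^D$, regarded as an orbifold quotient of $C^D$, represents a multiple of $e_{n,D}$ of the order of $D^{-n}$.
We replace this plane by a smooth variety, at the cost of a factor that does not depend on $D$.

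\subsection{Projective surfaces}
In complex dimension $2$ we obtain the following result.

\begin{theorem}\label{thm:surfaces}
For every positive rational number $q$ there is a smooth complex projective surface $X$ with $\SV X=q$.
It can be chosen so that $K_X$ is ample and $\pi_1(X)$ has a subgroup of finite index that is a direct product of surface groups.
\end{theorem}

In particular, the rational realization theorem of Heuer and L\"oh holds within the class of manifolds with linear fundamental group.
By the theorem of Aubin and Yau \cite{Aub78,Yau78}, it also holds within the class of Einstein $4$-manifolds.

Theorem~\ref{thm:surfaces} rests on the exact formula $\SV{e_{2,D}}=48(D-1)/D$ for even $D$ (Theorem~\ref{thm:norm}).
For $D=2$ this is Bucher-Karlsson's computation of the simplicial volume of a product of two surfaces \cite{Buc08}.
We deduce the upper bound from her result.
For the lower bound we construct a new bounded cocycle, by adding a nonlinear correction to a cup square.

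\subsection{Higher dimensions}
For $n\ge3$ we do not know the seminorm of $e_{n,D}$, but rough bounds suffice to answer Question~\ref{q:gap}.

\begin{theorem}\label{thm:dense}
For every $n\ge2$, the simplicial volumes of smooth complex projective varieties of dimension $n$ with ample canonical bundle form a dense subset of $[0,\infty)$.
\end{theorem}

The same phenomenon has an application outside complex geometry.
A closed oriented $d$-manifold is a \emph{URC-manifold} if every closed oriented $d$-manifold receives a map of nonzero degree from one of its finite covers.
Such a manifold has positive simplicial volume.
Gaifullin proved that smooth URC-manifolds exist in every dimension \cite{Gai13}.
In his search for the smallest ones \cite{Gai16}, he raised the problem of finding the infimum of their simplicial volumes.
For $d=2,3$ every manifold with positive simplicial volume is a URC-manifold (for $d=3$ this is \cite[Corollary~1.4]{Sun}), and the infimum is positive.
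We settle the remaining dimensions.

\begin{theorem}\label{thm:urc}
Let $d\ge4$.
The infimum of the simplicial volumes of URC-manifolds of dimension $d$ is zero.
Moreover, if $M$ is a closed oriented smooth $d$-manifold with $\SV M>0$, then some URC-manifold of dimension $d$ has simplicial volume $\SV M$.
\end{theorem}

\subsection*{Structure of the paper}
Section~\ref{sec:pre} collects the known results that we use.
In Section~\ref{sec:upper} we bound the seminorm of $e_{n,D}$.
In Section~\ref{sec:construction} we construct the varieties and prove Theorem~\ref{thm:dense}.
Section~\ref{sec:surfaces} contains the exact computation for $n=2$ and the proof of Theorem~\ref{thm:surfaces}.
Theorem~\ref{thm:urc} is proved in Section~\ref{sec:urc}, and we close with some questions in Section~\ref{sec:questions}.

\section{Preliminaries}\label{sec:pre}
Manifolds and varieties are connected, and homology and cohomology have real coefficients.

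\subsection{Simplicial volume}
The $\ell^1$-seminorm $\SV\alpha$ of a singular homology class $\alpha$ is the infimum of $\sum\abs{a_\sigma}$ over the cycles $\sum a_\sigma\sigma$ that represent it.
The simplicial volume $\SV M$ of a closed oriented manifold is the seminorm of its fundamental class.
We need the following facts; where no reference is given, see \cite{Gro82,Fri17}.
\begin{itemize}
\item Continuous maps do not increase the seminorm.
A map between connected finite complexes that induces an isomorphism of fundamental groups preserves it (Gromov's mapping theorem).
\item The simplicial volume is multiplicative under finite covers, and $\SV{M\times N}\ge\SV M\SV N$.
\item If $c$ is a singular cocycle with $\abs{c(\sigma)}\le1$ for every simplex $\sigma$, then $\SV\alpha\ge\langle c,\alpha\rangle$.
\item Let $\Alt$ be the signed average over all permutations of the vertices of a simplex.
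It is a chain map of norm at most $1$, chain homotopic to the identity \cite[Appendix~B]{FM11}.
We use the same symbol for the dual operator on cochains.
\item We have $\SV C=4$ and, by \cite{Buc08}, $\SV{C\times C}=\frac32\SV C^2=24$.
\end{itemize}

\subsection{Complete intersections}
The next statement follows by applying the theorems of Bertini and Lefschetz one divisor at a time; see \cite[Chapter~3]{Laz04}.

\begin{theorem}\label{thm:BL}
Let $V$ be a smooth projective variety of dimension $N>n\ge2$, and let $Z\subset V$ be an algebraic subset of codimension greater than $n$.
Let $\cL_1,\dots,\cL_{N-n}$ be ample line bundles on $V$, each with a linear system without base points.
Then general members of these systems meet transversally in a smooth connected variety $W$ of dimension $n$, disjoint from $Z$.
The map $\pi_1(W)\to\pi_1(V)$ is an isomorphism, and $[W]$ is Poincar\'e dual to $\prod_jc_1(\cL_j)$.
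\end{theorem}

\section{Symmetric classes in powers of a curve}\label{sec:upper}
Let $\iota$ be the hyperelliptic involution of $C$.
The group $(\Z/2)^D$ acts on $C^D$ by applying $\iota$ to the coordinates.
Let $\theta_i\in H^2(C^D)$ be the pull-back of the orientation class of the $i$-th factor, and put $\theta_I=\prod_{i\in I}\theta_i$.

\begin{lemma}\label{lemma:average}
Let $c:\{1,\dots,D\}\to\{1,\dots,n\}$ be any function, and let $e_c$ be the sum of the classes $[C^I]$ over the subsets $I$ that $c$ maps bijectively onto $\{1,\dots,n\}$.
Then $\SV{e_c}\le\SV{C^n}$.
\end{lemma}
\begin{proof}
Define $\varphi:C^n\to C^D$ by $\varphi(x)=(x_{c(1)},\dots,x_{c(D)})$, and let $\alpha$ be the average of the translates of $\varphi_*[C^n]$ under $(\Z/2)^D$.
Then $\SV\alpha\le\SV{C^n}$.
The involution $\iota$ acts as $-1$ on $H_1(C)$ and trivially on $H_0(C)$ and $H_2(C)$.
By the K\"unneth formula, the invariant class $\alpha$ is therefore a linear combination of the classes $[C^I]$ with $\abs I=n$.
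The coefficient of $[C^I]$ is $\langle\theta_I,\alpha\rangle=\langle\varphi^*\theta_I,[C^n]\rangle$, which is $1$ if $c|_I$ is bijective and $0$ otherwise.
Hence $\alpha=e_c$.
\end{proof}

\begin{corollary}\label{cor:bounds}
For $D\ge n$ we have
\[ 4^n\le\SV{e_{n,D}}\le\frac{n^n}{n!}\SV{C^n}. \]
If $D$ is even, then $\SV{e_{2,D}}\le48(D-1)/D$.
\end{corollary}
\begin{proof}
The projection to the first $n$ factors sends $e_{n,D}$ to $[C^n]$, which gives the lower bound.
The average of $e_c$ over all functions $c$ is $\frac{n!}{n^n}e_{n,D}$, which gives the upper bound.
If $n=2$ and $D$ is even, we average only over the functions that take each value $D/2$ times.
Such a function separates $D^2/4$ of the $\binom D2$ pairs, so the average is $\frac{D}{2(D-1)}e_{2,D}$.
Its seminorm is at most $\SV{C\times C}=24$.
\end{proof}

\section{The construction}\label{sec:construction}
The goal of this section is the following proposition.
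Its essential feature is that $N_n$ does not depend on $D$.

\begin{proposition}\label{prop:construction}
For every $n\ge2$ there is a positive integer $N_n$ with the following property.
For all integers $D\ge2n$ and $m\ge1$ there is a smooth projective variety $X$ of dimension $n$ such that $K_X$ is ample, $\pi_1(X)$ contains $\pi_1(C)^D$ with finite index, and
\[ \SV X=m\,N_n\,\frac{(D-n)!}{D!}\,\SV{e_{n,D}}. \]
\end{proposition}

We first cut out a subvariety $Y\subset C^D$ that is preserved by a large finite group acting with small stabilizers.
Then we make the action free by passing to a complete intersection in a projective bundle over $Y$.
The second step is a version of the Godeaux--Serre construction \cite{Ser58}, in the relative form used by Kresch and Vistoli \cite{KV04}; we have to keep track of the degree.

Let $h:C\to\PP^1$ be the quotient by $\iota$, and let $R\subset\PP^1$ be its set of branch points.
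The group $G=(\Z/2)^D\rtimes S_D$ acts on $C^D$, and the finite morphism
\[ \rho:C^D\to\Sym^D\PP^1=\PP^D,\qquad \rho(x)=h(x_1)+\dots+h(x_D), \]
is $G$-invariant.
Thus $\cH=\rho^*\cO(1)$ is an ample $G$-equivariant line bundle.
It is generated by invariant sections, and the stabilizer of any point acts trivially on the fibre over that point.
Since $\cO(1)$ pulls back to $\cO(1,\dots,1)$ on $(\PP^1)^D$, we have $c_1(\cH)=2\sum_i\theta_i$.
We put $\kappa=4^n(2n)!$.

\begin{lemma}\label{lemma:Y}
Let $\Lambda\subset\PP^D$ be a general linear subspace of dimension $n$.
Then $Y=\rho^{-1}(\Lambda)$ is a smooth $G$-invariant variety of dimension $n$, and:
\begin{enumerate}[label=(\arabic*)]
\item The map $\pi_1(Y)\to\pi_1(C^D)$ is an isomorphism;
\item $[Y]=2^{D-n}(D-n)!\,e_{n,D}$ in $H_{2n}(C^D)$;
\item For every $y\in Y$, the stabilizer $G_y$ has order dividing $\kappa$ and acts faithfully on $T_yY$.
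\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be the set of $x\in C^D$ such that $\{h(x_1),\dots,h(x_D)\}\setminus R$ has fewer than $D-n$ elements.
It is algebraic, of codimension greater than $n$.
By Theorem~\ref{thm:BL}, $Y$ is smooth, connected, disjoint from $Z$, and satisfies (1).
Since $\theta_i^2=0$, its class is dual to $c_1(\cH)^{D-n}=2^{D-n}(D-n)!\sum_{\abs J=D-n}\theta_J$, which gives (2).

Let $y\in Y$.
Suppose that $a$ points of $\PP^1\setminus R$ occur exactly once among the $h(y_i)$, and that $b$ of them occur more than once.
Then $a+b\ge D-n$ and $a+2b\le D$, so $a\ge D-2n$.
An element of $G_y$ fixes each of the $a$ corresponding indices and acts trivially on these coordinates.
Hence $G_y$ embeds in $(\Z/2)^{2n}\rtimes S_{2n}$, which has order $\kappa$.

Finally, a general $\Lambda$ contains a sum of $D$ distinct points outside $R$, so $G$ acts faithfully on $Y$.
An automorphism of finite order of a connected manifold that fixes a point and has trivial differential there is the identity.
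This completes the proof of (3).
\end{proof}

Consider the $G$-equivariant vector bundle $E=(TY\oplus\cO_Y)^{\oplus(n+1)}$, of rank $r=(n+1)^2$.
Let $\pi:P\to Y$ be the bundle of lines in $E$.
For an integer $j$, set $\cL_j=\cO_P(\kappa)\otimes\pi^*\cH^j$.

\begin{lemma}\label{lemma:P}
The points of $P$ with nontrivial stabilizer form an algebraic subset of codimension greater than $n$.
For all large $j$, the bundles $\cL_j$ and $K_P\otimes\cL_j^{r-1}$ are ample, and the $G$-invariant sections of $\cL_j$ have no common zero.
\end{lemma}
\begin{proof}
Let $g\ne1$ fix $y\in Y$.
By Lemma~\ref{lemma:Y}, $g$ has at least two distinct eigenvalues on $E_y$, and each of them has multiplicity at least $n+1$.
So the fixed set of $g$ has codimension at least $n+1$ in every fibre of $\pi$ that it meets.
This proves the first assertion.

The two line bundles have degrees $\kappa$ and $\kappa(r-1)-r$ on the fibres of $\pi$.
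These degrees are positive and $\cH$ is ample, so both bundles are ample for large $j$.

The sections of $\cL_j$ are the sections of $\Sym^\kappa E^*\otimes\cH^j$ over $Y$.
Given a line $\ell\subset E_y$, choose a linear form $\lambda$ on $E_y$ that is nonzero on all the lines $g\ell$ with $g\in G_y$.
The polynomial
\[ \Bigl(\prod_{g\in G_y}g\cdot\lambda\Bigr)^{\kappa/\abs{G_y}} \]
has degree $\kappa$, is $G_y$-invariant, and is nonzero on $\ell$.
Tensoring with a generator of $\cH_y^j$ gives a $G_y$-invariant vector in the fibre of $\Sym^\kappa E^*\otimes\cH^j$.
For large $j$, Serre's vanishing theorem provides a section that takes this value at $y$ and vanishes at the other points of the orbit $Gy$.
The sum of its $G$-translates is an invariant section of $\cL_j$ that does not vanish at $\ell$.

Thus the common zero sets of the invariant sections of the bundles $\cL_j$ have empty intersection.
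These algebraic sets decrease with $j$, because $\cH$ is generated by invariant sections.
Hence they are empty for large $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Fix $j$ as in Lemma~\ref{lemma:P}.
Let $\widetilde X\subset P$ be the common zero set of $r-2$ general invariant sections of $\cL_j$ and one general invariant section of $\cL_j^m$.
Since $\dim P=n+r-1$, Theorem~\ref{thm:BL} shows that $\widetilde X$ is a smooth variety of dimension $n$ on which $G$ acts freely.
By adjunction, its canonical bundle is the restriction of $K_P\otimes\cL_j^{r-2+m}$, which is ample.
Therefore $X=\widetilde X/G$ is a smooth projective variety with ample canonical bundle.

Each of the maps $\widetilde X\to P\to Y\to C^D$ induces an isomorphism of fundamental groups.
By B\'ezout's theorem in a general fibre of $\pi$, the map $\widetilde X\to Y$ has degree $m\kappa^{r-1}$.
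The mapping theorem and Lemma~\ref{lemma:Y} now give
\[ \SV X=\frac{\lVert\widetilde X\rVert}{\abs G}=\frac{m\kappa^{r-1}\,2^{D-n}(D-n)!}{2^DD!}\SV{e_{n,D}}. \]
This is the required formula, with $N_n=\kappa^{r-1}/2^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By Corollary~\ref{cor:bounds}, the numbers $N_n\frac{(D-n)!}{D!}\SV{e_{n,D}}$ are positive and tend to $0$ as $D\to\infty$.
By Proposition~\ref{prop:construction}, all their positive integer multiples are simplicial volumes of varieties as in the statement.
\end{proof}

\section{Varieties of dimension 2}\label{sec:surfaces}
In this section we show that the second bound in Corollary~\ref{cor:bounds} is sharp.

\begin{theorem}\label{thm:norm}
For every even $D\ge2$ we have $\SV{e_{2,D}}=48(D-1)/D$.
\end{theorem}

This implies our main result.

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
For even $D\ge4$, the surface given by Proposition~\ref{prop:construction} has simplicial volume $48N_2m/D^2$.
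Write $q=a/b$ with $a,b$ positive integers, and take $D=48N_2b$ and $m=48N_2ab$.
\end{proof}

It remains to prove the lower bound in Theorem~\ref{thm:norm}.
The natural cocycle to use is the alternated cup square of the average of the orientation cocycles of the $D$ factors, but its norm is too large in general.
We first describe its values in terms of cyclic orders on five points.
Then we add two correction terms, which lower the norm without changing the cohomology class.

\subsection{Cyclic orders on five points}
For alternating $2$-cocycles $f,g$ on the simplex with vertices $0,\dots,4$, put
\[ B(f,g)=3\Alt(f\cup g)(0,1,2,3,4). \]
Writing $f_{ij}=f(0,i,j)$, we have
\begin{equation}\label{eq:B}
B(f,g)=\tfrac12\bigl(f_{12}g_{34}+f_{34}g_{12}-f_{13}g_{24}-f_{24}g_{13}+f_{14}g_{23}+f_{23}g_{14}\bigr).
\end{equation}
Indeed, $f$ and $g$ are obtained by integrating constant $2$-forms over the faces, and the right-hand side is a fixed multiple of the integral of their wedge product.
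So a permutation of the vertices multiplies it by the sign of the permutation.
Among the $120$ terms of the alternating sum, the $24$ in which $f$ and $g$ share the vertex $0$ add up to $8$ times the right-hand side.
The same then holds for each of the five vertices, and \eqref{eq:B} follows.
In particular, $B$ is symmetric and has signature $(3,3)$.

We identify a cyclic order on $\{0,\dots,4\}$ with the cocycle $f$ that is $1$ on positively ordered triples and $-1$ on negatively ordered ones; thus $-f$ is the reverse order.
We write a cyclic order as $(0\,a\,b\,c\,d)$, and call it \emph{even} or \emph{odd} according to the sign $\sgn f$ of the permutation $abcd$.
Even permutations of the five points act transitively on the orders of each parity, and odd permutations exchange the two parities.
Computations like those in the first two parts of the next lemma go back to \cite{Buc08}.

\begin{lemma}\label{lemma:table}
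The form $B$ has the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $B(f,f)=\sgn f$, and $B(f,g)=\pm1$ whenever $f$ and $g$ have the same parity.
\item For every $f$ there is exactly one order $f^*$ of the opposite parity with $B(f,f^*)=2$.
All other orders $g$ of that parity have $B(f,g)\le0$.
For $f=(0\,1\,2\,3\,4)$ we have $f^*=(0\,3\,1\,4\,2)$.
\item Call two odd orders $g,g'$ \emph{adjacent} if $B(g,g')=1$.
An odd order $g$ is adjacent to $-g$ and to exactly five other orders, its \emph{proper neighbours}.
None of these is adjacent to $-g$, and no three of them are pairwise adjacent.
In particular, no four odd orders are pairwise adjacent.
\end{enumerate}
\end{lemma}
\begin{proof}
For $f=(0\,1\,2\,3\,4)$ and $g=(0\,a\,b\,c\,d)$, formula \eqref{eq:B} gives the following values.
\[
\begin{array}{c|l|r}
\text{parity of }g&abcd&B(f,g)\\\hline
\text{even}&1234,\ 1342,\ 1423,\ 2314,\ 3124,\ 3412&1\\
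\text{even}&4321,\ 2431,\ 3241,\ 4132,\ 4213,\ 2143&-1\\
\text{odd}&3142&2\\
\text{odd}&2413&-2\\
\text{odd}&\text{the other ten}&0
\end{array}
\]
Parts (1) and (2) follow by permuting the five points.

After an odd permutation, (3) becomes the same statement about the even order $f$, with adjacency defined by $B=-1$.
The table shows that $f$ is adjacent to $-f$ and to five other orders $g$, and these satisfy $B(-f,g)=1$.
The rotation $i\mapsto i+1\pmod 5$ preserves $B$ and fixes only the orders $\pm f$ and $\pm f^*$, so it permutes the five proper neighbours cyclically.
The graph they span is therefore edgeless, a pentagon, or complete.
If it were complete, then together with $f$ they would give six vectors whose Gram matrix has $1$ on the diagonal and $-1$ elsewhere.
This matrix has five positive eigenvalues, which is impossible in signature $(3,3)$.
\end{proof}

A cyclic order on the entries of a quadruple $(z_0,z_1,z_2,z_3)$ has \emph{type} $k\in\{1,2,3\}$ if $z_0$ is opposite to $z_k$.
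A transposition of the quadruple exchanges two types and fixes the third.
For a cyclic order $f$ on five points, let $\tau_j(f)$ be the type of its restriction to $(0,\dots,\hat\jmath,\dots,4)$.

\begin{lemma}\label{lemma:types}
If $f=(0\,1\,2\,3\,4)$, then $\tau_j(f)=2$ for all $j$, while $\tau_j(f^*)$ is $1$ for even $j$ and $3$ for odd $j$.
If $g'\ne\pm g$ are any two orders, then $\tau_j(g')\ne\tau_j(g)$ for at least two indices $j$.
\end{lemma}
\begin{proof}
The first assertion is read off from $f^*=(0\,3\,1\,4\,2)$.
For the second, note that two points that are consecutive in a cyclic order are opposite in none of its five restrictions, while two nonconsecutive points are opposite in exactly two of them.
If $g$ and $g'$ have the same type in four restrictions, then the five nonconsecutive pairs of $g$ are also those of $g'$.
This forces $g'=\pm g$.
\end{proof}

\subsection{The cocycle}
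Let $T=(S^1)^D$.
A tuple of points of $T$ is \emph{generic} if, for every $i$, the $i$-th coordinates of its points are distinct.
We work with the complex of functions on generic tuples, with the usual coboundary $\delta$, cup product and alternation.
Let $\ori_i$ be the $2$-cocycle that is $1$ or $-1$ according to the cyclic orientation of the $i$-th coordinates.

Consider the odd nondecreasing function
\[ \psi(x)=\max\Bigl\{-\tfrac1{25},\ \min\bigl\{\tfrac1{25},\tfrac25x\bigr\}\Bigr\}. \]
Since $\frac25x-x^2\le\frac1{25}$ for all $x$, it satisfies
\begin{equation}\label{eq:psi}
\psi(x)\ge\tfrac25x-\max\{x,0\}^2 .
\end{equation}
For a generic quadruple, let $p_k$ be the proportion of the $D$ coordinates in which it has type $k$.
Reading indices modulo $3$, we define a $3$-cochain by
\[
\beta=\begin{cases}
\frac15\psi(p_k-p_{k+1})&\text{if }p_{k+2}<\min\{p_k,p_{k+1}\},\\
0&\text{if the minimum of }p_1,p_2,p_3\text{ is attained more than once.}
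\end{cases}
\]
Exchanging two of the $p_k$ changes the sign of $\beta$, so $\beta$ is alternating.
Note that $\abs{\delta\beta}\le\frac1{25}$.
Our cocycle is
\begin{equation}\label{eq:F}
F=\frac3{D^2}\sum_{i,j=1}^D\Alt(\ori_i\cup\ori_j)-\frac9{5D}\sum_{i=1}^D\Alt(\ori_i\cup\ori_i)+\delta\beta .
\end{equation}

\begin{proposition}\label{prop:F}
On every generic quintuple we have $\abs F\le1$.
\end{proposition}

We will use the theorem of Motzkin and Straus \cite{MS65}.
It states that if a graph has no $k+1$ pairwise adjacent vertices, and $\mu$ is a nonnegative weighting of its vertices of total mass $t$, then the sum of $\mu(g)\mu(g')$ over the ordered pairs of adjacent vertices is at most $(1-\frac1k)t^2$.

\begin{proof}
As $F$ is alternating, it suffices to prove that $F\le1$.
Fix a generic quintuple.
Each coordinate determines a cyclic order on $\{0,\dots,4\}$; let $\mu(f)$ be the proportion of coordinates that give the order $f$.
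Let $u$ and $t$ be the total masses of the even and of the odd orders, so that $u+t=1$, and put $s=u-t$.
By Lemma~\ref{lemma:table}(1),
\[ F=\Phi+\delta\beta,\qquad\text{where}\quad\Phi=\sum_{f,g}\mu(f)\mu(g)B(f,g)-\tfrac35s . \]
If $\Phi\le\frac{24}{25}$ there is nothing to prove, so we assume that $\Phi>\frac{24}{25}$.

Let $A$ be the sum of $\mu(g)\mu(g')$ over the ordered pairs of adjacent odd orders.
In the sum defining $\Phi$, the pairs of even orders contribute at most $u^2$, and the pairs of odd orders contribute exactly $2A-t^2$.
Using Lemma~\ref{lemma:table}(2) for the mixed pairs, we get
\begin{equation}\label{eq:Phi}
\Phi\le u^2+2A-t^2+4\sum_{g\text{ odd}}\mu(g)\mu(g^*)-\tfrac35s .
\end{equation}

\paragraph{Case 1:} Every odd order has mass at most $t/2$.

By Lemma~\ref{lemma:table}(3) and the Motzkin--Straus theorem, $A\le\frac23t^2$.
The sum in \eqref{eq:Phi} is at most $ut/2$.
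Therefore
\[ \Phi\le u^2+\tfrac13t^2+2ut-\tfrac35s=\tfrac25+\tfrac65t-\tfrac23t^2\le\tfrac{47}{50}, \]
contrary to our assumption.

\paragraph{Case 2:} Some odd order $g_0$ has mass greater than $t/2$.

Let $f_0=g_0^*$.
After an even permutation of the quintuple, we may assume that $f_0=(0\,1\,2\,3\,4)$.
Write
\[ \mu(f_0)=u-a,\qquad\mu(g_0)=t-b,\qquad\text{with }a\ge0\text{ and }0\le b<t/2 . \]
Let $v\le b$ be the mass of the proper neighbours of $g_0$, and let $b'$ be the mass of the odd orders that are neither equal nor adjacent to $g_0$.
We split $A$ into three parts.
The pairs containing $g_0$ contribute $2(t-b)(b-b')$.
The pairs of neighbours of $g_0$ contribute at most $v^2/2$, by Lemma~\ref{lemma:table}(3) and the Motzkin--Straus theorem.
The remaining pairs contribute at most $2bb'$.
Since $b\le t-b$, we obtain $A\le2(t-b)b+v^2/2$.
Moreover, the sum in \eqref{eq:Phi} is at most $(t-b)(u-a)+ab$.
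We substitute these bounds, use $u^2-t^2=s$ and $4ut=1-s^2$, and put $w=s+2b$.
This gives
\begin{equation}\label{eq:main}
\Phi\le1+\tfrac25s-w^2+v^2-4a(t-2b).
\end{equation}

We first deduce that $\mu$ is concentrated near $f_0$ and $g_0$.
Put $z=w-\frac15$.
From \eqref{eq:main}, $v\le b$ and $\Phi>\frac{24}{25}$ we get
\begin{equation}\label{eq:small}
z^2+b\bigl(\tfrac45-b\bigr)+4a(t-2b)<\tfrac2{25},
\end{equation}
and the three terms on the left are nonnegative.
The middle term exceeds $\frac2{25}$ when $\frac18\le b\le\frac12$, so $b<\frac18$.
Then $\frac45-b>\frac23$, and \eqref{eq:small} gives $b<\frac3{25}-\frac32z^2$.
Hence
\[ b+\tfrac12\abs z<\tfrac3{25}+\tfrac1{24}<\tfrac16 . \]
Now $t-2b=\frac25-\frac12z-b$ and $u=\frac35+\frac12z-b$.
Using \eqref{eq:small} once more to bound $a$, we conclude that
\begin{equation}\label{eq:ranges}
v\le b<\tfrac18,\qquad t-2b>\tfrac15,\qquad u>\tfrac{13}{30},\qquad a<\tfrac1{10}.
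\end{equation}

Next we estimate $\delta\beta$.
For the $j$-th face of the quintuple, let $P_j$ and $Q_j$ be the proportions of the types $\tau_j(f_0)$ and $\tau_j(g_0)$, which are distinct by Lemma~\ref{lemma:types}.
The third type has proportion at most $a+b$.
By \eqref{eq:ranges}, we have $P_j\ge u-a>a+b$ and $Q_j\ge t-b>a+b$, so the third type is strictly the rarest.
By Lemma~\ref{lemma:types}, the value of $\beta$ on this face is $\frac15\psi(Q_j-P_j)$ for even $j$ and $\frac15\psi(P_j-Q_j)$ for odd $j$.
Thus
\[ \delta\beta=-\frac15\sum_{j=0}^4\psi(P_j-Q_j). \]
Let $v_j$ be the mass of the proper neighbours $g$ of $g_0$ with $\tau_j(g)\ne\tau_j(g_0)$.
Then $Q_j\le t-v_j+a$, so $P_j-Q_j\ge s-2a+v_j$.
Since $s-2a+v_j\le w$, inequality \eqref{eq:psi} yields
\[ \psi(P_j-Q_j)\ge\tfrac25(s-2a+v_j)-w^2 . \]
By the last assertion of Lemma~\ref{lemma:types}, $\sum_jv_j\ge2v$.
Therefore
\[ \delta\beta\le-\tfrac25s+\tfrac45a-\tfrac4{25}v+w^2 . \]
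Adding this to \eqref{eq:main} and using \eqref{eq:ranges}, we obtain
\[ F\le1-v\bigl(\tfrac4{25}-v\bigr)-4a\bigl(t-2b-\tfrac15\bigr)\le1 .\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Write $C=\Gamma\backslash\mathbb H^2$ and identify $S^1$ with $\partial\mathbb H^2$, so that $\Gamma^D$ acts on $T$.
For $x\in(\mathbb H^2)^D$, let $\nu_x$ be the product of the visual probability measures based at the coordinates of $x$.
A bounded, measurable, $\Gamma^D$-invariant function $c$ on generic $(k+1)$-tuples defines a singular cochain on $C^D$ by
\[ \widehat c(\sigma)=\int c\ d\nu_{x_0}\cdots d\nu_{x_k}, \]
where $x_0,\dots,x_k$ are the vertices of a lift of $\sigma$.
This makes sense because almost every tuple is generic.
The map $c\mapsto\widehat c$ commutes with $\delta$ and $\Alt$, and does not increase the supremum norm.

The signed area of geodesic triangles is an invariant cocycle on $\mathbb H^2\cup\partial\mathbb H^2$, and on ideal triangles it is $\pi$ times the orientation.
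By the usual prism formula, $\pi\,\widehat{\ori}_i$ is therefore cohomologous to the area cocycle of the $i$-th factor.
Since $C$ has area $4\pi$, the cocycle $\widehat{\ori}_i$ represents $4\theta_i$.

We can now identify the class of $\widehat F$ from \eqref{eq:F}.
For $i\ne j$ the $i$-th and $j$-th coordinates are independent, so the cochain associated with $\ori_i\cup\ori_j$ is $\widehat{\ori}_i\cup\widehat{\ori}_j$.
For $i=j$ it is the pull-back of a $4$-cocycle on $C$, and hence a coboundary.
Thus $\widehat F$ represents $\frac{48}{D^2}\sum_{i\ne j}\theta_i\theta_j$.
By Proposition~\ref{prop:F},
\[ \SV{e_{2,D}}\ge\langle\widehat F,e_{2,D}\rangle=\frac{48}{D^2}\,D(D-1). \]
The reverse inequality is in Corollary~\ref{cor:bounds}.
\end{proof}

\section{Manifolds that virtually dominate all others}\label{sec:urc}
Lemma~\ref{lemma:average} used the hyperelliptic involution.
For sums of classes coming from different factors, no symmetry is needed.
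In degree $2$, the next lemma is close to the known behaviour of stable commutator length in direct products (see \cite{Cal09} for background).
Cycles that are killed by each face operator, which appear in the proof, were studied in connection with simplicial volume in \cite{LM}.

\begin{lemma}\label{lemma:max}
Let $X_1,\dots,X_D$ be path-connected spaces, and let $\alpha_i\in H_d(X_i)$ with $d\ge1$.
Regard each $\alpha_i$ as a class in $X_1\times\dots\times X_D$ through the inclusion of the $i$-th factor.
Then $\SV{\alpha_1+\dots+\alpha_D}=\max_i\SV{\alpha_i}$.
\end{lemma}
\begin{proof}
The projections to the factors give the inequality $\ge$.
Let $K>\max_i\SV{\alpha_i}$, and represent $\alpha_i$ by a cycle $z_i$ of norm less than $K$ in the image of $\Alt$.
The face operators satisfy $\partial_jz_i=(-1)^j\partial_0z_i$, so $\partial z_i=0$ implies that $\partial_jz_i=0$ for every $j$.
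In particular, the positive and negative parts of $z_i$ have the same mass.
Adding the same multiple of one simplex to both, we can write $z_i=\frac K2(\mu_i^+-\mu_i^-)$, where $\mu_i^\pm$ are finitely supported probability measures on singular simplices.

A singular simplex of the product is a tuple of singular simplices of the factors.
So we can form the chain
\[ z=\tfrac K2\bigl(\mu_1^+\otimes\dots\otimes\mu_D^+-\mu_1^-\otimes\dots\otimes\mu_D^-\bigr)
=\sum_{i=1}^D\mu_1^-\otimes\dots\otimes\mu_{i-1}^-\otimes z_i\otimes\mu_{i+1}^+\otimes\dots\otimes\mu_D^+ , \]
which has norm at most $K$.
The chain $z_i\otimes\mathrm{id}_{\Delta^d}$ in $X_i\times\Delta^d$ is killed by every face operator and projects to $z_i$, so it is a cycle representing $\alpha_i$.
The $i$-th summand of $z$ is a convex combination of its images under maps $X_i\times\Delta^d\to\prod_kX_k$, each homotopic to the projection to $X_i$ followed by the inclusion of that factor.
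Hence $z$ is a cycle representing $\alpha_1+\dots+\alpha_D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:urc}]
Fix a smooth URC-manifold $U$ of dimension $d$ \cite{Gai13}.
Let $\Z/D$ act on $U^D$ by permuting the factors cyclically, and freely on $S^3$ by rotations.
Put $Z=(U^D\times S^3)/(\Z/D)$.
The classes $\alpha_1,\dots,\alpha_D\in H_d(U^D\times S^3)$ of the factors $U$ are permuted cyclically, so they have the same image $\gamma\in H_d(Z)$.
By Lemma~\ref{lemma:max}, $\SV\gamma\le\SV U/D$.

Let $M$ be any closed oriented smooth $d$-manifold.
The class $[M]+\gamma\in H_d(M\times Z)$ is represented by a map $M\#U\to M\times Z$.
Since $d\ge4$, connected sums with $S^1\times S^{d-1}$ and surgeries on circles turn it into a map $M'\to M\times Z$ that represents the same class and induces an isomorphism of fundamental groups.
By the mapping theorem and Lemma~\ref{lemma:max},
\[ \SV{M'}=\max\{\SV M,\SV\gamma\}. \]

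Pull back the cover $M\times U^D\times S^3\to M\times Z$ to $M'$.
The fundamental class of the resulting cover of $M'$ maps to the transfer of $[M]+\gamma$, which is $D[M]+\alpha_1+\dots+\alpha_D$.
Projecting to the first factor $U$ gives a map of degree $1$.
Hence $M'$ is a URC-manifold.

Taking $M=S^d$ and $D\to\infty$ proves the first assertion.
If $\SV M>0$, taking $D\ge\SV U/\SV M$ proves the second.
\end{proof}

\section{Other questions}\label{sec:questions}
Heuer and L\"oh also found closed $4$-manifolds with transcendental simplicial volume \cite{HL24}.
The surfaces in Theorem~\ref{thm:surfaces} only give rational values.

\begin{question}
Is there a smooth complex projective surface with irrational simplicial volume?
\end{question}

Theorem~\ref{thm:surfaces} would extend to dimension $n$ if one had a suitable formula for the seminorm of $e_{n,D}$.
The case $D=n$ is the computation of $\SV{C^n}$.

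\begin{question}
For $n\ge3$, is every positive rational number the simplicial volume of a smooth projective variety of dimension $n$?
\end{question}

Finally, our varieties are not aspherical, because their fundamental groups have virtual cohomological dimension $2D>2n$.

\begin{question}
Does Question~\ref{q:gap} have a positive answer for aspherical projective varieties?
\end{question}

\end{document}
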